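\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}{\mathfrak{i}^{(p)}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Composition operators and the R\'enyi QNEC]{Composition Operators and the
R\'enyi Quantum Null Energy Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L52, 47B33, 81T05}

\begin{abstract}
By changing weights in composition operators on Haagerup $L^p$-spaces, we prove
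the R\'enyi quantum null energy condition for every half-sided modular inclusion
and every real order $p\geq 1$. For several commuting translations we obtain joint
convexity. The same operators close the gap left by Le Merdy and Zadeh in a
question of Haagerup, Junge and Xu.
\end{abstract}

\maketitle

\section{Introduction}

When two probability measures are restricted to smaller and smaller
$\sigma$-algebras, their R\'enyi divergence decreases, and in general it does so
at an arbitrary rate. Quantum field theory supplies decreasing families of von
Neumann algebras for which much more is expected. They have the form
$\M_t=e^{itP}\M e^{-itP}$, where $P$ is a positive operator annihilating a cyclic
and separating vector $\Omega$, the vacuum. Given a second state $\psi$, let
\[
F_p(t)=D_p\bigl(\psi|_{\M_t}\,\big\|\,\omega_\Omega|_{\M_t}\bigr)
\]
be its sandwiched R\'enyi divergence of order $p$ from the vacuum state
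$\omega_\Omega$. For $p=1$ this is the relative entropy. The convexity of $F_1$ is
the quantum null energy condition (QNEC) of Bousso, Fisher, Leichenauer and Wall
\cite{BFLW}. In the operator algebraic setting it was proved by Ceyhan and
Faulkner \cite{CF}, and again by Hollands and Longo \cite{HL}.

Lashkari \cite{La} conjectured that $F_p$ is convex for other orders as well. This
is known as the R\'enyi QNEC. Moosa, Rath and Su \cite{MRS} established its local
form for free bosonic fields when $p>1$, and found counterexamples for $p<1$. Roy
\cite{Ro} treated free fermions. The strongest general result known to us is that
of Kibe and Roy \cite{KR}. They proved the conjecture for all half-sided modular
inclusions when $p\geq2$ is an \emph{integer}, by showing that Kosaki's $L^p$-norm
is log-convex under the translations. We adopt their formulation of the problem.

Two questions remain. The first is the conjecture itself for non-integer $p$. The
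second arises when there are several commuting translations, as happens for the
cuts of a null plane \cite{CTT}. A one-parameter theorem then gives convexity only
in those directions in which the algebras are nested, and one may ask whether
$F_p$ is convex in all directions. Theorem \ref{main} answers both questions. For
one translation, $F_p$ is convex for every real $p\geq1$ and every normal state,
whereas for $\frac12\leq p<1$ this fails for every nontrivial translation. For
several translations and $p\geq1$, $F_p$ is jointly convex on each forward orthant
at whose vertex it is finite. We do not know of an earlier proof of this last
statement even for $p=1$.

Our method starts from an idea of Goldstein and Labuschagne \cite{GLa}. They let a
morphism $\alpha$ act on Haagerup $L^p$-spaces as a composition operator
$h^{1/(2p)}xh^{1/(2p)}\mapsto h^{1/(2p)}\alpha(x)h^{1/(2p)}$, and they analyse this
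operator by splitting off a change of weights, which is implemented by a
multiplier. In section 3 we express $F_p$ through an orbit $t\mapsto C_t\xi$ of
such operators. In section 4 we change weights at each point of the orbit, from
the vacuum to the functional with density $(C_t\xi)^p$. The multiplier allows us to
show that a bounded perturbation of $P$ is related to the new weight exactly as $P$
is related to the vacuum. No expansion of a $p$-th power into a product is needed,
and this is why $p$ may be any real number greater than $1$.

Section 3 also contains a by-product. Haagerup, Junge and Xu \cite{HJX} asked
whether their extension theorem for positive maps remains true for the
non-symmetric embeddings $x\mapsto h^{(1-\theta)/p}xh^{\theta/p}$. For $2$-positive
maps Le Merdy and Zadeh \cite{LZ} showed that it does when $|2\theta-1|\leq p-1$,
and they gave counterexamples when $|2\theta-1|>\sqrt{p-1}$. Theorem \ref{emb} shows
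that the first bound is the exact one.

No knowledge of quantum field theory is needed in what follows.

\section{Prerequisites}

Let $\M$ be a von Neumann algebra with a faithful normal state $\varphi$. We write
$L^p(\M)$ for the Haagerup spaces \cite{Tp}, $\tr$ for the trace functional on
$L^1(\M)$, $h_\psi\in L^1(\M)$ for the density of $\psi\in\M_*$, and $p^*$ for the
index conjugate to $p$. Put $h=h_\varphi$. The algebra acts by left multiplication
on $H=L^2(\M)$, where $\langle u,v\rangle=\tr(v^*u)$. The vector $\Omega=h^{1/2}$ is
cyclic and separating, with modular conjugation $Ju=u^*$. Every von Neumann algebra
with a cyclic and separating unit vector is spatially of this form.

For $1\leq p<\infty$ put $\ip(x)=h^{1/(2p)}xh^{1/(2p)}$. The cone $\ip(\M_+)$ is dense
in $L^p(\M)_+$ \cite{GLi}, and Kosaki's interpolation theorem \cite{Ko1} gives
\begin{equation}\label{interp}
\|\ip(x)\|_p\leq\|x\|^{1-1/p}\|h^{1/2}xh^{1/2}\|_1^{1/p}
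\leq\|x\|^{1-1/p}\|x\Omega\|^{1/p}.
\end{equation}
For $p>1$ the map $\xi\mapsto\xi^{p-1}$ is norm continuous from $L^p(\M)_+$ to
$L^{p^*}(\M)_+$ (see \cite{Ri}).

For $k\in L^1(\M)_+$ the relative modular operator $\Delta_k$ is the positive
self-adjoint operator on $H$ whose square root is the closure of
$y\Omega\mapsto k^{1/2}y$ $(y\in\M)$. Suppose that $k$ has support $1$. Then
$\Delta_k$ is injective and $\Delta_k^{is}\M\Delta_k^{-is}=\M$. Moreover, for
$0\leq r\leq\frac12$ the space $\M\Omega$ is a core for $\Delta_k^r$, and
\begin{equation}\label{relmod}
\Delta_k^r\,y\Omega=k^ryh^{1/2-r}\qquad(y\in\M).
\end{equation}
We write $\Delta=\Delta_h$ and $\sigma_s(y)=\Delta^{is}y\Delta^{-is}$. An element $y$ is
\emph{entire} if $s\mapsto\sigma_s(y)$ extends to an entire function. In that case
$\Delta^wy\Omega=\sigma_{-iw}(y)\Omega$ for $w\in\mathbb C$, and
$h^ry=\sigma_{-ir}(y)h^r$ for $r\geq0$. The \emph{Gaussian means}
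$y_n=\sqrt{n/\pi}\int e^{-ns^2}\sigma_s(y)\,ds$ of any $y\in\M$ are entire, satisfy
$\|y_n\|\leq\|y\|$, and converge strongly to $y$.

Let $S$ be an injective positive self-adjoint operator, and let $X,Y$ be bounded.
The inclusion $YS\subset SX$ is equivalent to
\begin{equation}\label{weak}
\langle Xu,Sv\rangle=\langle YSu,v\rangle\qquad(u,v\in\dom S).
\end{equation}
It is therefore preserved by sums, products and weak limits of pairs $(X,Y)$, and
it implies $X^*S\subset SY^*$. We shall use the following \emph{continuation
criterion} \cite[9.24]{SZ}: the inclusion holds if and only if
$s\mapsto S^{is}XS^{-is}$ has a bounded weakly continuous extension to the strip
$-1\leq\im\zeta\leq0$ which is holomorphic inside and equals $Y$ at $-i$.

Finally we recall the sandwiched R\'enyi divergences of a normal state $\psi$
\cite{BST,Je1}. For $1<p<\infty$,
\[
D_p(\psi\|\varphi)=p^*\log\|\xi\|_p\quad\text{if }
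h_\psi=h^{1/(2p^*)}\xi h^{1/(2p^*)}\text{ with }\xi\in L^p(\M)_+,
\]
and $D_p(\psi\|\varphi)=\infty$ if there is no such $\xi$. For $p=1$ we take Araki's
relative entropy $D_1(\psi\|\varphi)=\int r\log r\,d\nu(r)$, where $\nu$ is the
spectral measure of $\Delta_{h_\psi}$ in the vector $\Omega$. Call $\psi$
\emph{dominated} if it is majorised by a multiple of $\varphi$. For such $\psi$ all
these numbers are finite, and $D_p(\psi\|\varphi)\to D_1(\psi\|\varphi)$ as
$p\downarrow1$.

For $\frac12\leq p<1$ we need only three properties of $D_p$ \cite{BST,Je2}. It is
nonnegative and vanishes exactly when the two states agree. It does not increase
under restriction to a von Neumann subalgebra. For the vector states
$\omega_\Psi,\omega_\Omega$ of $B(H)$ it equals
$\frac{p}{p-1}\log|\langle\Psi,\Omega\rangle|^2$.

\section{Defining the composition operators of a translation}

\begin{definition}
A \emph{half-sided translation with $d$ parameters} is a strongly continuous
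unitary representation $U(t)=\exp i(t_1P_1+\dots+t_dP_d)$ of $\R^d$ on $H$ such that
\begin{enumerate}
\item each $P_j$ is positive, and $U(t)\Omega=\Omega$ for all $t$;
\item the algebra $\M_t=U(t)\M U(t)^*$ is contained in $\M$ for all
$t\in\R_+^d=[0,\infty)^d$.
\end{enumerate}
For $t\in\R^d_+$ we write $\alpha_t$ for the endomorphism $x\mapsto U(t)xU(t)^*$ of
$\M$. When $d=1$ we write $P$ for $P_1$.
\end{definition}

Every half-sided modular inclusion is of the form $\M_1\subset\M$ for such a
translation with $d=1$ \cite{Wi,AZ}. Examples with $P\neq0$ are given by the
lightlike translations of a wedge algebra of the free field. Borchers' theorem
\cite{Bo,Fl}, applied to each $P_j$, states that
\begin{equation}\label{borchers}
\Delta^{is}P_j\Delta^{-is}=e^{-2\pi s}P_j,\qquad JP_jJ=P_j .
\end{equation}
In particular $JU(t)J=U(-t)$.

Since $\alpha_t$ is unital and positive and $\varphi\circ\alpha_t=\varphi$, the formula
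\[
C_t(\ip(x))=\ip(\alpha_t(x))\qquad(x\in\M)
\]
defines a positive contraction $C_t$ of $L^p(\M)$ \cite[Theorem 5.1]{HJX}. This is
the composition operator induced by $\alpha_t$ in the sense of \cite{GLa}. For a
general endomorphism, restriction of states is described by the adjoint of a
composition operator. Here the second relation in \eqref{borchers} lets us use
$C_t$ itself.

\begin{lemma}\label{restr}
Let $1<p<\infty$, and let $\psi$ be a normal state with
$h_\psi=h^{1/(2p^*)}\xi h^{1/(2p^*)}$, where $\xi\in L^p(\M)_+$. Then
\[
D_p(\psi\circ\alpha_t\|\varphi)=p^*\log\|C_t\xi\|_p\qquad(t\in\R_+^d).
\]
\end{lemma}

\begin{proof}
For $x,y\in\M$ we have
\begin{align*}
\tr(h^{1/2}\alpha_t(x)h^{1/2}y)&=\langle U(t)x\Omega,Jy\Omega\rangle\\
&=\langle x\Omega,JU(t)y\Omega\rangle=\tr(h^{1/2}xh^{1/2}\alpha_t(y)).
\end{align*}
Thus
$\tr(h^{1/(2p^*)}(C_t\eta)h^{1/(2p^*)}y)=\tr(h^{1/(2p^*)}\eta h^{1/(2p^*)}\alpha_t(y))$
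for $\eta\in\ip(\M)$, and by continuity for all $\eta\in L^p(\M)$. Taking $\eta=\xi$
identifies the density of $\psi\circ\alpha_t$.
\end{proof}

It is natural to ask whether another embedding of $\M$ in $L^p(\M)$ could have been
used to define $C_t$. The answer is not needed in section 4, but it settles the
question of Haagerup, Junge and Xu for $2$-positive and for completely positive
maps: a single state-preserving endomorphism fails to extend in every case not
covered by the positive result of \cite{LZ}.

\begin{theorem}\label{emb}
Let $d=1$, $P\neq0$, $t>0$, $1\leq p<\infty$ and $0\leq\theta\leq1$. The map
\[
h^{(1-\theta)/p}xh^{\theta/p}\mapsto h^{(1-\theta)/p}\alpha_t(x)h^{\theta/p}
\qquad(x\in\M)
\]
is bounded in the norm of $L^p(\M)$ if and only if $|2\theta-1|\leq p-1$.
\end{theorem}

\begin{proof}
If $|2\theta-1|\leq p-1$, the map is bounded with any $2$-positive
$\varphi$-preserving map in place of $\alpha_t$ \cite{LZ}. Otherwise one of the two
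exponents exceeds $\frac12$, and by taking adjoints we may assume that
$r=(1-\theta)/p>\frac12$. Suppose that the map has finite norm $N$. Taking $x=1$
shows that $N\geq1$.

For entire $x,y$ consider the entire function
\[
f(w)=\langle U(t)\Delta^{-w}x\Omega,\Delta^{\bar w}y\Omega\rangle,
\]
which is bounded on each vertical strip. Since $y^*h^r=h^r\sigma_{-ir}(y)^*$,
\[
f(r)=\tr\bigl(h^{1-1/p}y^*\,h^r\alpha_t(\sigma_{ir}(x))h^{\theta/p}\bigr).
\]
Also $h^r\sigma_{ir}(x)h^{\theta/p}=xh^{1/p}$, so H\"older's inequality gives
$|f(r)|\leq N\|x\|\|y\|$. Replacing $x,y$ by $\sigma_{-s}(x),\sigma_{-s}(y)$ gives the
same bound at $r+is$. It is obvious on the imaginary axis, and hence it holds for
$0\leq\re w\leq r$ by the three lines theorem.

The function $g_{x,y}(\zeta)=\langle e^{i\zeta P}x\Omega,y\Omega\rangle$ is continuous
on the closed upper half-plane and holomorphic inside. By \eqref{borchers},
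$f(w)=g_{x,y}(te^{2\pi iw})$ for imaginary $w$, and therefore for
$0\leq\re w\leq\frac12$. Choose $0<\beta<\frac\pi2$ with $\pi+\beta\leq2\pi r$. We have
shown that $g_{x,y}$ extends holomorphically to the sector $0<\arg\zeta<\pi+\beta$,
with modulus at most $N\|x\|\|y\|$. By Gaussian means and Montel's theorem this is
true for all $x,y\in\M$.

Now fix $s_0\in\R$ and let $s>\max(s_0,0)$. On the closed upper half-plane
$g_{\alpha_s(x),y}(\zeta)=g_{x,y}(\zeta+s)$. The sector contains the open disc with
centre $s_0-s$ and radius $(s-s_0)\sin\beta$. Hence $g_{x,y}|_\R$ is differentiable at
$s_0$, and Cauchy's estimate gives
\[
|g_{x,y}'(s_0)|\leq\frac{N\|x\|\|y\|}{(s-s_0)\sin\beta}.
\]
Letting $s\to\infty$, we find that every $g_{x,y}$ is constant on $\R$. This forces
$P=0$, a contradiction.
\end{proof}

\section{Changing weights and proving convexity}

We first prove that the norm is log-convex along the positive orbits of $C_t$, and
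afterwards return to divergences.

\subsection*{Orbits of the composition operators}

Throughout this subsection $1<p<\infty$ is fixed, and
\[
\gamma=\pi/p\in(0,\pi),\qquad \mu=ie^{i\gamma}=-\sin\gamma+i\cos\gamma,\qquad
T=\Delta^{1/(2p)}.
\]
In steps (I)--(IV), $P$ stands for any one of the generators $P_j$. By
\eqref{borchers} we have $T^{is}PT^{-is}=e^{-\gamma s}P$.

\subsubsection*{Preamble to the construction}

The following formal computation serves only as motivation. If $P$ belonged to
$\M$, then \eqref{borchers} would read $h^wPh^{-w}=e^{2\pi iw}P$, and we would get
$C_t\xi=e^{t\mu P}\xi e^{t\bar\mu P}$. Up to a unitary conjugation this is a two-sided
multiplication by $e^{-t\sin\gamma\,P}$, and log-convexity of the norm would be easy.

No nonzero element of $\M$ satisfies \eqref{borchers}. Nevertheless, at each point
$\xi$ of a smooth orbit we shall find a self-adjoint $b\in\M$, depending on $\xi$,
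which can stand in for $P$. The curve $e^{t\mu b}\xi e^{t\bar\mu b}$ will agree with
the orbit to first order, and the norming functional of $\xi$ will annihilate the
second order difference. There are five steps:
\begin{enumerate}
\item[(I)] passing to elements which are analytic for the modular group;
\item[(II)] changing weights from $h$ to $k=\xi^p$, and constructing $b$;
\item[(III)] proving Borchers' relation for $\Delta_k$ and $P-b$;
\item[(IV)] differentiating against the norming functional;
\item[(V)] estimating the norm to second order.
\end{enumerate}

\subsubsection*{Step (I): Reducing to regular elements}

Let $\D$ be the set of those $x\in\M$ for which there is $\delta(x)\in\M$ with
\begin{equation}\label{delta}
\langle\delta(x)u,v\rangle=i\langle xu,Pv\rangle-i\langle xPu,v\rangle
\qquad(u,v\in\dom P).
\end{equation}
Equivalently, $x$ leaves $\dom P$ invariant and $i(Px-xP)\subset\delta(x)$. Thus $\D$
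is a unital $*$-algebra, and $\delta$ is a $*$-derivation with $\sigma$-weakly closed
graph. Since $\|\delta(y^n)\|\leq n\|y\|^{n-1}\|\delta(y)\|$, power series show that
$e^l\in\D$ for $l\in\D$, with
\begin{equation}\label{duhamel}
\delta(e^l)=\int_0^1e^{rl}\delta(l)e^{(1-r)l}\,dr.
\end{equation}
Likewise, if $x\in\D$ is positive and invertible, expansion in powers of $1-x/\|x\|$
shows that $x^{-1}$ and $\log x$ belong to $\D$. We call such an $x$ \emph{regular} if
$\delta(x)x^{-1}$ is entire.

\begin{lemma}\label{regular}
Let $x\in\D$ be positive and invertible. There are regular elements $x_n$ such that
$x_n\to x$ and $\delta(x_n)\to\delta(x)$ strongly, and such that the sequences $(x_n)$,
$(x_n^{-1})$ and $(\delta(x_n))$ are bounded.
\end{lemma}

\begin{proof}
Let $l=\log x$. By \eqref{borchers}, $\sigma_s(l)\in\D$ and
$\delta(\sigma_s(l))=e^{2\pi s}\sigma_s(\delta(l))$. So the Gaussian means $l_n$ of $l$
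belong to $\D$, and
\[
\delta(l_n)=\sqrt{n/\pi}\int_\R e^{-ns^2+2\pi s}\sigma_s(\delta(l))\,ds.
\]
These elements are entire and uniformly bounded, and they converge strongly to
$\delta(l)$. Put $x_n=e^{l_n}$. By \eqref{duhamel},
$\delta(x_n)x_n^{-1}=\int_0^1e^{rl_n}\delta(l_n)e^{-rl_n}\,dr$, which is entire. The
remaining claims follow from \eqref{duhamel} and the strong continuity of
multiplication on bounded sets.
\end{proof}

\subsubsection*{Step (II): Changing weights}

Given a positive invertible $x\in\M$, put
\[
\xi=\ip(x),\qquad k=\xi^p\in L^1(\M)_+,\qquad A=\Delta_k^{1/p}.
\]
As in \cite{GLa}, the change from $h$ to $k$ is implemented by a multiplier. In the
present case it can be read off from a polar decomposition.

\begin{lemma}\label{mult}
The support of $k$ is $1$, and there is an invertible $a\in\M$ with $a^*a=x$ and
$k^{1/(2p)}=ah^{1/(2p)}$. Moreover
\[
A^{1/2}=aT=Ta^*,\qquad A=TxT.
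\]
\end{lemma}

\begin{proof}
The element $x^{1/2}h^{1/(2p)}$ of $L^{2p}(\M)$ has left and right support $1$. Its
polar decomposition is therefore $v\xi^{1/2}$ with $v\in\M$ unitary, and we put
$a=v^*x^{1/2}$. By \eqref{relmod}, the closed operators $A^{1/2}$ and $aT$ agree on
$\M\Omega$, which is a core for both. Hence they are equal. Taking adjoints gives
$A^{1/2}=Ta^*$, and then $A=(Ta^*)(aT)$.
\end{proof}

We now construct $b$. The contour integral below is of the kind familiar from
proofs of Tomita's theorem.

\begin{lemma}\label{b}
Let $x$ be regular. There are $b,c\in\M$ with $b=b^*$ such that
\[
cT\subset Tb,\qquad \delta(x)=\mu c^*x+\bar\mu xc,\qquad
\|b\|\leq\frac{\|x^{-1}\|\,\|\delta(x)\|}{2\sin\gamma}.
\]
\end{lemma}

\begin{proof}
Let $y=(a^{-1})^*\delta(x)a^{-1}$. This element is self-adjoint, and
$\|y\|\leq\|x^{-1}\|\|\delta(x)\|$. Since $z=\delta(x)x^{-1}$ is entire, the continuation
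criterion provides a bounded $z'$ with $z'T\subset Tz$. As $a^*y=za^*$, we get
\[
z'A^{1/2}=z'Ta^*\subset Tza^*=A^{1/2}y.
\]
By the same criterion, $Y(s)=A^{is}yA^{-is}$ has a bounded weakly continuous
extension to $-\frac12\leq\im\zeta\leq0$, holomorphic inside, and
$Y(s-\frac i2)A^{1/2}\subset A^{1/2}Y(s)$ for real $s$. The reflection
$Y(\bar\zeta)=Y(\zeta)^*$ extends it to $|\im\zeta|\leq\frac12$. All values of $Y$ lie in
$\M$, because its commutator with any element of $\M'$ vanishes on $\R$. Put
\[
\kappa(s)=\frac{e^{2\gamma s}}{1+e^{2\pi s}},\qquad
b=-\int_\R\kappa(s)Y(s)\,ds,\qquad b'=-\int_\R\kappa(s)Y(s-\tfrac i2)\,ds.
\]
Since $0<\gamma<\pi$, the function $\kappa$ is integrable, with integral
$1/(2\sin\gamma)$. So $b$ is self-adjoint and obeys the stated bound, and
$b'A^{1/2}\subset A^{1/2}b$.

The function $m(\zeta)=e^{2\gamma\zeta}/(1-e^{2\pi\zeta})$ decays exponentially at both
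ends of the strip $|\im\zeta|\leq\frac12$. Its only pole there is at $0$, with residue
$-1/(2\pi)$, and $m(s\pm\frac i2)=e^{\pm i\gamma}\kappa(s)$. Integrating $mY$ round the
strip gives
\[
-e^{-i\gamma}b'+e^{i\gamma}(b')^*=-iy,\qquad\text{that is,}\qquad
y=\mu(b')^*+\bar\mu b'.
\]
Let $c=a^{-1}b'a$. Then $cT=a^{-1}b'A^{1/2}\subset a^{-1}A^{1/2}b=Tb$. Finally
$xc=a^*b'a$, and so $\delta(x)=a^*ya=\mu c^*x+\bar\mu xc$.
\end{proof}

\subsubsection*{Step (III): Carrying Borchers' relation over to the new weight}

This is the main step. Its last part adapts the periodicity argument in Florig's
proof \cite{Fl} of Borchers' theorem.

\begin{proposition}\label{newB}
Let $x$ be regular, and let $b$ be as in Lemma \ref{b}. Then $B=P-b$ is positive, and
\[
\Delta_k^{is}B\Delta_k^{-is}=e^{-2\pi s}B\qquad(s\in\R).
\]
\end{proposition}

\begin{proof}
Let $K=P-e^{-i\gamma}c$, with domain $\dom P$. On this domain
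\[
i(K^*x-xK)=\delta(x)-\mu c^*x-\bar\mu xc=0.
\]
Both $x$ and $x^{-1}$ leave $\dom P$ invariant, so $K^*=xKx^{-1}$. It follows that
$K_0=x^{1/2}Kx^{-1/2}$ is self-adjoint. The spectrum of $K$ is therefore real, and
since $P\geq0$ it lies in $[-\|c\|,\infty)$. That of $B$ lies in $[-\|b\|,\infty)$.

Let $\Sigma=\{\lambda\neq0:\gamma<\arg\lambda<2\pi\}$. For $\lambda\in\Sigma$ the function
$\zeta\mapsto(\lambda-e^{-\gamma\zeta}P)^{-1}$ is bounded and holomorphic on
$-1\leq\im\zeta\leq0$, and it extends $s\mapsto T^{is}(\lambda-P)^{-1}T^{-is}$. Hence
\[
(\lambda-e^{i\gamma}P)^{-1}T\subset T(\lambda-P)^{-1}.
\]
We also have $cT\subset Tb$, while $\lambda-B=\lambda-P+b$ and
$\lambda-e^{i\gamma}K=\lambda-e^{i\gamma}P+c$. Comparing the two Neumann series term by
term, we obtain
\begin{equation}\label{inter}
\langle(\lambda-B)^{-1}u,Tv\rangle=\langle(\lambda-e^{i\gamma}K)^{-1}Tu,v\rangle
\qquad(u,v\in\dom T)
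\end{equation}
whenever $\lambda\in\Sigma$ is at distance greater than $\max(\|b\|,\|c\|)$ from the
boundary of $\Sigma$.

Inside $\Sigma$, the left side of \eqref{inter} is holomorphic off the slit
$I_1=[-\|b\|,0)$, and the right side is holomorphic off the slit
$I_2=e^{i\gamma}[-\|c\|,0)$. Because $0<\gamma<\pi$, these slits lie on two different
rays contained in $\Sigma$. The set $\Sigma\setminus(I_1\cup I_2)$ is connected, so
\eqref{inter} holds on all of it, and each side extends holomorphically across its
own slit.

The left side is the Cauchy transform of the spectral measure of $B$ for the
vectors $u,Tv$. By Stieltjes inversion this measure vanishes on $(-\infty,0)$. Both
vectors range over dense subspaces, and so $B\geq0$. The same argument for the right
side, with the vectors $x^{1/2}Tu$ and $x^{-1/2}v$, gives $K_0\geq0$. Thus
\eqref{inter} holds throughout $\Sigma$.

Take $\lambda=-e^{i\gamma}/r$ with $r>0$. By \eqref{weak}, we get
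\[
(1+rK)^{-1}T\subset T(1+re^{-i\gamma}B)^{-1},\qquad
(1+re^{i\gamma}B)^{-1}T\subset T(1+rK^*)^{-1},
\]
the second inclusion being the adjoint form of the first. Since
$(1+rK^*)^{-1}x=x(1+rK)^{-1}$ and $A=TxT$, they combine to give
\begin{equation}\label{full}
(1+re^{i\gamma}B)^{-1}A\subset A(1+re^{-i\gamma}B)^{-1}\qquad(r>0).
\end{equation}

Now let $u,v$ have compact spectral support with respect to $\log A$, and put
\[
f(w)=\bigl\langle(1+e^{i\gamma(1-2w)}B)^{-1}A^{-w}u,A^{\bar w}v\bigr\rangle
\qquad(0\leq\re w\leq1).
\]
The argument of $e^{i\gamma(1-2w)}$ stays in $[-\gamma,\gamma]$, and $B\geq0$. Therefore
$f$ is bounded and continuous on the strip, and holomorphic inside. By \eqref{full}
with $r=e^{2\gamma s}$ we have $f(1+is)=f(is)$. So $f$ extends to a bounded periodic
entire function, and is constant. The equality $f(is)=f(0)$ says that
\[
A^{is}(1+e^{2\gamma s}e^{i\gamma}B)^{-1}A^{-is}=(1+e^{i\gamma}B)^{-1}.
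\]
Hence $A^{is}BA^{-is}=e^{-2\gamma s}B$. Replacing $s$ by $ps$ finishes the proof.
\end{proof}

\subsubsection*{Step (IV): Differentiating against the norming functional}

\begin{proposition}\label{key}
Let $x\in\D$ be positive and invertible, and let $\xi=\ip(x)$. There is a self-adjoint
$b\in\M$ such that the operator $L_b\eta=\mu b\eta+\bar\mu\eta b$ on $L^p(\M)$ satisfies
\begin{enumerate}
\item $\ip(\delta(x))=L_b\xi$;
\item $\tr\bigl(\xi^{p-1}\,\ip(\delta(y))\bigr)=\tr\bigl(\xi^{p-1}L_b(\ip(y))\bigr)$ for
every $y\in\D$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume first that $x$ is regular, and take $b,c$ from Lemma \ref{b}. Put
$q=1/(2p^*)$, so that $q+1/(2p)=\frac12$ and $k^{2q}=\xi^{p-1}$. Applying $cT\subset Tb$
to $\Omega$ gives $ch^{1/2}=h^{1/(2p)}bh^q$. As $h$ has support $1$, it follows that
$ch^{1/(2p)}=h^{1/(2p)}b$. Now (1) results from applying $\ip$ to
$\delta(x)=\mu c^*x+\bar\mu xc$.

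For (2), note that $B\Omega=-b\Omega$. So for $v\in\dom P$ and imaginary $w$,
Proposition \ref{newB} gives
\begin{equation}\label{cont}
\langle\Delta_k^w\Omega,Bv\rangle=-e^{-2\pi iw}\langle\Delta_k^wb\Omega,v\rangle.
\end{equation}
Both $\Omega$ and $b\Omega$ lie in $\dom\Delta_k^{1/2}$, so \eqref{cont} persists for
$0\leq\re w\leq\frac12$. Take $w=q$, for which $-e^{-2\pi iw}=e^{i\gamma}$. By
\eqref{relmod} and the self-adjointness of $B$, the vector $k^qh^{1/(2p)}$ lies in
$\dom P$, and
\[
P(k^qh^{1/(2p)})=bk^qh^{1/(2p)}+e^{i\gamma}k^qbh^{1/(2p)}.
\]
Since $JPJ=P$, the vector $\Phi=h^{1/(2p)}k^q$ lies in $\dom P$ too, and
\[
P\Phi=\Phi b+e^{-i\gamma}h^{1/(2p)}bk^q.
\]
For $y\in\D$ we therefore have
\begin{align*}
\langle y\Phi,P\Phi\rangle&=\tr(b\Phi^*y\Phi)+e^{i\gamma}\tr(\xi^{p-1}\,b\,\ip(y)),\\
\langle yP\Phi,\Phi\rangle&=\tr(\Phi^*y\Phi b)+e^{-i\gamma}\tr(\xi^{p-1}\,\ip(y)\,b).
\end{align*}
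The first terms on the right are equal. As
$\tr(\xi^{p-1}\ip(\delta(y)))=\langle\delta(y)\Phi,\Phi\rangle$, (2) follows from
\eqref{delta}.

For general $x$ take $x_n$ as in Lemma \ref{regular}, with corresponding $\xi_n$ and
$b_n$. The estimate in Lemma \ref{b} shows that $(b_n)$ is bounded, so it has a
self-adjoint $\sigma$-weak cluster point $b$. By \eqref{interp}, $\xi_n\to\xi$ and
$\ip(\delta(x_n))\to\ip(\delta(x))$ in $L^p(\M)$. Hence also $\xi_n^{p-1}\to\xi^{p-1}$ in
$L^{p^*}(\M)$. Along a subnet on which $b_n\to b$, identity (1) passes to the weak
limit in $L^p(\M)$, and (2) passes to the limit for each fixed $y$.
\end{proof}

\begin{remark}
For regular $x$, the choice $w=\frac12$ in \eqref{cont} gives $(P-b-JbJ)k^{1/2}=0$. In
this sense the new weight is a vacuum for a bounded perturbation of the
translation.
\end{remark}

\subsubsection*{Step (V): Estimating the norm}

We now use all the generators, and write $\D_j$ and $\delta_j$ for the objects which
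step (I) attaches to $P_j$.

\begin{proposition}\label{logconv}
For $\xi\in L^p(\M)_+$, $s,t\in\R_+^d$ and $0<\lambda<1$,
\[
\|C_{\lambda s+(1-\lambda)t}\,\xi\|_p\leq\|C_s\xi\|_p^{\lambda}\,\|C_t\xi\|_p^{1-\lambda}.
\]
\end{proposition}

\begin{proof}
Consider elements of the form
\[
x=\epsilon1+\int g(s)\alpha_s(x_0)\,ds,
\]
where $\epsilon>0$, $x_0\in\M_+$, and $g$ is a smooth probability density with compact
support in $(0,\infty)^d$. If $\epsilon\to0$ and the support of $g$ shrinks to $0$, then
$x$ stays bounded and $x\Omega\to x_0\Omega$. By \eqref{interp}, the elements $\ip(x)$
are thus dense in $L^p(\M)_+$. Since each $C_t$ is a contraction, it suffices to fix
such an $x$ and prove that
\[
f(t)=\log\|\ip(\alpha_t(x))\|_p
\]
is convex on $\R_+^d$. The function
$\alpha_t(x)=\epsilon1+\int g(s-t)\alpha_s(x_0)\,ds$ is smooth in norm. Together with its
derivatives it takes values in $\bigcap_j\D_j$, and on these functions
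$\partial/\partial t_j$ acts as $\delta_j$. In particular $f$ is continuous.

Fix $t\in(0,\infty)^d$ and an arbitrary direction $e\in\R^d$. For small real $r$ put
$x(r)=\alpha_{t+re}(x)$ and $\xi(r)=\ip(x(r))$. From now on write $\xi=\xi(0)$ and
$k=\xi^p$. Rescaling $x$ only adds a constant to $f$, so we may assume that
$\tr(k)=1$. Apply Proposition \ref{key} to $x(0)$ and each $P_j$, obtaining elements
$b_j$, and put $b=\sum_je_jb_j$. We have $x'(0)=\sum_je_j\delta_j(x(0))$ and
$x''(0)=\sum_je_j\delta_j(x'(0))$. So part (1), and part (2) with $y=x'(0)$, give
\[
\xi'(0)=L_b\xi,\qquad
\tr(\xi^{p-1}\xi''(0))=\tr(\xi^{p-1}L_b\xi'(0))=\tr(\xi^{p-1}L_b^2\xi).
\]
By Taylor's formula in $L^p(\M)$,
\begin{equation}\label{taylor}
\xi(r)=e^{rL_b}\xi+r^2\eta+o(r^2),\qquad\text{where }\tr(\xi^{p-1}\eta)=0.
\end{equation}

Let $u_r=e^{ir\cos\gamma\,b}$ and $m_r=e^{-r\sin\gamma\,b}$, so that
$e^{rL_b}\xi=u_rm_r\xi m_ru_r^*$. The element $u_r\xi^{p-1}u_r^*$ has norm $1$ in
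$L^{p^*}(\M)$, and it tends to $\xi^{p-1}$ as $r\to0$. Pairing it with \eqref{taylor}
gives
\[
\|\xi(r)\|_p\geq\tr(\xi^{p-1}m_r\xi m_r)+o(r^2).
\]
By the Cauchy--Schwarz inequality against the unit vector $k^{1/2}$, followed by
Jensen's inequality,
\[
\tr(\xi^{p-1}m_r\xi m_r)=\|k^{1/(2p^*)}m_rk^{1/(2p)}\|_2^2\geq\tr(km_r)^2
\geq e^{-2r\sin\gamma\,\tr(kb)}.
\]
Thus $f(t+re)\geq f(t)-2r\sin\gamma\,\tr(kb)+o(r^2)$ for $r$ of either sign, and
\begin{equation}\label{schwarz}
\liminf_{r\to0}\frac{f(t+re)+f(t-re)-2f(t)}{r^2}\geq0.
\end{equation}

This holds at every point of $(0,\infty)^d$ and in every direction. Suppose that $f$
were not convex on some segment in $(0,\infty)^d$, parametrised by $r$. After
subtracting an affine function and adding a small positive multiple of $r^2$, it
would attain its maximum at an interior point of the segment. This contradicts
\eqref{schwarz}. Hence $f$ is convex on $(0,\infty)^d$, and by continuity on $\R^d_+$.
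\end{proof}

\subsection*{From norms to divergences}

To include the order $p=1$ for all states of finite relative entropy, we need an
approximation lemma. Its proof combines Kosaki's variational method \cite{Ko2} with
the following facts from Araki's perturbation theory (see \cite[Chapter 12]{OP} and
\cite{DJP}). Each self-adjoint $l\in\M$ determines a nonzero normal positive
functional $\varphi^l$ such that:
\begin{itemize}
\item the maximum of $\chi(l)-D_1(\chi\|\varphi)$ over normal states $\chi$ equals
$\log\varphi^l(1)$, and is attained at $\varphi^l/\varphi^l(1)$;
\item if a bounded sequence of self-adjoint elements $l_n$ converges strongly to $l$,
then $\varphi^{l_n}\to\varphi^l$ in norm;
\item if $l$ is entire, then $\varphi^l$ is majorised by a multiple of $\varphi$.
\end{itemize}

\begin{lemma}\label{approx}
Let $\psi$ be a normal state with $D_1(\psi\|\varphi)<\infty$. There are dominated
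states $\psi_n$ such that
$D_1(\psi_n\circ\alpha_t\|\varphi)\to D_1(\psi\circ\alpha_t\|\varphi)<\infty$ for every
$t\in\R_+^d$.
\end{lemma}

\begin{proof}
On the hermitian part of $\M_*$, let $E(\chi)=D_1(\chi\|\varphi)$ for states $\chi$, and
$E(\chi)=\infty$ otherwise. This function is convex and lower semicontinuous
\cite{OP}. Let $E_0$ be the convex function which equals $E$ on dominated states and
is infinite elsewhere. Their Legendre transforms satisfy $E_0^*\leq E^*$. Given
$l=l^*\in\M$ with Gaussian means $l_n$, the states
$\chi_n=\varphi^{l_n}/\varphi^{l_n}(1)$ are dominated, and
\[
E_0^*(l)\geq\chi_n(l)-E(\chi_n)=\log\varphi^{l_n}(1)+\chi_n(l-l_n)\longrightarrow E^*(l).
\]
So $E_0^*=E^*$, and by the Fenchel--Moreau theorem $E$ is the lower semicontinuous
hull of $E_0$. Hence there are dominated states $\psi_n\to\psi$ in norm with
$E(\psi_n)\to E(\psi)$.

For a normal state $\chi$ and $\lambda>0$ put
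\begin{align*}
G_\lambda(\chi)&=\frac1{1+\lambda}
-\langle\Delta_{h_\chi}(\Delta_{h_\chi}+\lambda)^{-1}\Omega,\Omega\rangle\\
&=\frac1{1+\lambda}-\inf_{y\in\M}
\bigl\{\varphi((1-y)^*(1-y))+\lambda^{-1}\chi(yy^*)\bigr\}.
\end{align*}
The second equality follows from the spectral theorem, because $\M\Omega$ is a core
for $\Delta_{h_\chi}^{1/2}$. Restricting $y$ to the scalars, and to $\alpha_t(\M)$, shows
that $0\leq G_\lambda(\chi\circ\alpha_t)\leq G_\lambda(\chi)$. The identity
$r\log r=\int_0^\infty\bigl(\frac r{1+\lambda}-\frac r{r+\lambda}\bigr)d\lambda$ gives
$E(\chi)=\int_0^\infty G_\lambda(\chi)\,d\lambda$.

Each $G_\lambda$ is norm continuous. Indeed, if $\chi_n\to\chi$ then
$h_{\chi_n}^{1/2}\to h_\chi^{1/2}$ by the Powers--St{\o}rmer inequality. So
$\Delta_{h_{\chi_n}}^{1/2}\to\Delta_{h_\chi}^{1/2}$ pointwise on the common core
$\M\Omega$, and hence in the strong resolvent sense.

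The functions $\lambda\mapsto G_\lambda(\psi_n\circ\alpha_t)$ therefore converge
pointwise to $G_\lambda(\psi\circ\alpha_t)$. Their majorants $G_\lambda(\psi_n)$ converge
pointwise to the integrable function $G_\lambda(\psi)$, with convergence of the
integrals. The generalised dominated convergence theorem completes the proof.
\end{proof}

\subsubsection*{The main result}

\begin{theorem}\label{main}
Let $U$ be a half-sided translation with $d$ parameters, let $\psi$ be a normal state
on $B(H)$, and put
\[
F_p(t)=D_p\bigl(\psi|_{\M_t}\,\big\|\,\omega_\Omega|_{\M_t}\bigr)\qquad(t\in\R^d).
\]
\begin{enumerate}
\item[(a)] If $1\leq p<\infty$ and $F_p(t_0)<\infty$, then $F_p$ is finite and jointly
convex on $t_0+\R_+^d$.
\item[(b)] If $d=1$ and $1\leq p<\infty$, then $F_p:\R\to[0,\infty]$ is convex.
\item[(c)] If $d=1$, $P\neq0$ and $\frac12\leq p<1$, then there is a vector state $\psi$
for which $F_p$ is finite and not convex.
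\end{enumerate}
\end{theorem}

\begin{proof}
\noindent\textbf{(a):} Define a state on $\M$ by $\psi_0(x)=\psi(U(t_0)xU(t_0)^*)$.
Conjugation by $U(t_0+t)$ is an isomorphism of $\M$ onto $\M_{t_0+t}$ which preserves
$\omega_\Omega$. Hence
\[
F_p(t_0+t)=D_p(\psi_0\circ\alpha_t\|\varphi)\qquad(t\in\R_+^d).
\]
For $p>1$ the claim now follows from Lemma \ref{restr} and Proposition
\ref{logconv}. If $\psi_0$ is dominated, then so is each $\psi_0\circ\alpha_t$. Letting
$p\downarrow1$, we see that $t\mapsto D_1(\psi_0\circ\alpha_t\|\varphi)$ is convex for
every dominated state $\psi_0$ of $\M$. By Lemma \ref{approx}, for any $\psi_0$ of finite
relative entropy this function is a finite pointwise limit of convex functions.

\medskip
\noindent\textbf{(b):} Let $s<t$. If $F_p(s)=\infty$, the convexity inequality between
$s$ and $t$ is trivial. Otherwise it follows from (a) with $t_0=s$.

\medskip
\noindent\textbf{(c):} Suppose that there is no such state. Let $l\in\M'$ be
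self-adjoint, and let $\psi=\omega_\Psi$ with $\Psi=e^{i\epsilon l}\Omega$. For small real
$\epsilon$ we have $\langle\Psi,\Omega\rangle\neq0$, and then
\[
0\leq F_p(t)\leq\frac p{p-1}\log|\langle\Psi,\Omega\rangle|^2<\infty\qquad(t\in\R).
\]
A bounded convex function on $\R$ is constant, and $F_p(0)=0$. So $\omega_\Psi$ and
$\omega_\Omega$ agree on every $\M_t$. Differentiating at $\epsilon=0$, we find that
$t\mapsto\langle U(t)y\Omega,l\Omega\rangle$ is real-valued for each self-adjoint
$y\in\M$. Since $P\geq0$, this function extends boundedly and holomorphically to the
upper half-plane. By reflection and Liouville's theorem it is constant. The vectors
$y\Omega$ span a dense subspace of $H$, and so do the vectors $l\Omega$. Hence $P=0$, a
contradiction.
\end{proof}

\end{document}
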